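\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

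\title{On Whitney's extension problem for ultradifferentiable functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Whitney's extension problem for functions, as opposed to jets, on arbitrary subsets of $\R^n$ in the non-quasianalytic ultradifferentiable setting. The criterion is an iterated test on pairs of points, and we determine the exact number of iterations that finite sets require.
\end{abstract}

\maketitle

\section{Introduction}

Two extension problems go back to Whitney. In the first \cite{Whitney34a}, a candidate for every partial derivative is given on a set $E\subseteq\R^n$. In the second \cite{Whitney34b}, one is given nothing but a function $f:E\to\R$. The ultradifferentiable theory has concentrated on the first problem. We write $\cB^{\{\om\}}$ and $\cB^{(\om)}$ for the Roumieu and the Beurling class on $\R^n$, with global estimates, that a weight function $\om$ determines in the sense of Braun, Meise, and Taylor \cite{BMT90}. The Denjoy--Carleman classes of a weight sequence $M_j=\mu_0\mu_1\cdots\mu_j$ are $\cB^{\{M\}}$ and $\cB^{(M)}$. The definitions are collected in Section \ref{sec:spaces}. A central result on the first problem reads as follows.

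\begin{theorem}\label{thm:known}
Let $\om$ be a concave non-quasianalytic weight function and $\si$ a weight function with $\si(t)=o(t)$. All Whitney ultrajets of class $\cB^{\{\si\}}$ on all compact sets have extensions in $\cB^{\{\om\}}$ if and only if
\begin{equation}\label{eq:heir}
\exists C>0\ \forall t>0:\quad \int_1^\infty\frac{\om(tu)}{u^2}\,du\le C\si(t)+C.
\end{equation}
\end{theorem}

Rainer and Schindl proved this in \cite{RS19} under a further condition on $\si$, which they removed in \cite{RS20}. The necessity of \eqref{eq:heir} is due to Bonet, Meise, and Taylor \cite{BMT92}. If \eqref{eq:heir} holds with $\si=\om$, then $\om$ is called \emph{strong}; this case was settled in \cite{BBMT91,Abanin01}. For Denjoy--Carleman classes see Bruna \cite{Bruna80} and Chaumat and Chollet \cite{CC94}, and for an overview see \cite{Rainer22}.

All these results start from a full jet. The present paper is about the second problem.

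\begin{question}\label{Q}
Let $\cB$ be an ultradifferentiable class, $E\subseteq\R^n$ any set, and $f:E\to\R$. How can one tell whether $f$ is the restriction of a function in $\cB$?
\end{question}

For $C^m$ in place of $\cB$ the question was answered by Whitney \cite{Whitney34b} if $n=1$, by Glaeser \cite{Glaeser58} if $m=1$, and by Fefferman \cite{Fef05,Fef06} in general, after work of Brudnyi and Shvartsman \cite{BS01} and of Bierstone, Milman, and Paw{\l}ucki \cite{BMP03}. We know of no earlier answer for arbitrary sets in an ultradifferentiable class, not even for the Gevrey classes. It cannot be obtained by solving the $C^m$ problem for each $m$ and watching the norms: in the plane, Gevrey growth of these norms does not give an extension in any prescribed class (Proposition \ref{prop:plane}).

To state our answer, put
\[
\bB(B):=\{F\in C^\infty(\R^n): |\p^\al F(x)|\le B_{|\al|}\text{ for all }x,\al\}
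\]
for a positive sequence $B=(B_j)$. Each class $\cB$ is the union of the sets $\bB(B)$, where $B$ runs through a family of sequences that we call the \emph{bounds for $\cB$}. For the Gevrey class of order $s>1$ one may think of $B_j=C^{j+1}j!^s$. Let $j^\infty_aF$ be the Taylor series of $F$ at $a$, and let $H_a$, for $a\in E$, be the set of formal power series with constant term $f(a)$. We refine these sets by a test that involves two points at a time:
\begin{equation}\label{eq:Gamma}
\begin{aligned}
\Ga^0_a(B)&:=H_a\cap j^\infty_a\bB(B),\\
\Ga^{l+1}_a(B)&:=\{P\in\Ga^l_a(B):\forall b\in E\ \exists G\in\bB(B):\ j^\infty_aG=P,\ j^\infty_bG\in\Ga^l_b(B)\}.
\end{aligned}
\end{equation}
One can read this as a game. An opponent names points of $E$ one after the other. Each point must be answered by a series that has the correct constant term and is compatible with the preceding answer. Older answers are forgotten, so a point that is named twice may receive different answers. In particular, a winning strategy does not provide a jet on $E$. Our main result says that it nevertheless yields an extension.

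\begin{theorem}\label{thm:main}
Let $\cB$ be $\cB^{\{\om\}}$ or $\cB^{(\om)}$ for a non-quasianalytic weight function $\om$, or let $\cB$ be $\cB^{\{M\}}$ or $\cB^{(M)}$ for a non-quasianalytic weight sequence $M$ with
\begin{equation}\label{eq:growth}
\exists C\ge1\ \forall j:\quad\log\mu_j\le C^j.
\end{equation}
For any $E\subseteq\R^n$ and $f:E\to\R$ the following are equivalent:
\begin{enumerate}
\item $f$ is the restriction of a function in $\cB$.
\item There is a bound $B$ for $\cB$ with $\Ga^l_a(B)\ne\emptyset$ for all $a\in E$ and $l\in\N$.
\end{enumerate}
\end{theorem}

No regularity is lost, and $\om$ need be neither strong nor concave. Condition \eqref{eq:growth} is much weaker than stability under differentiation, which means $\mu_j\le C^j$. We derive the theorem from a sharp statement on finite sets.

\begin{theorem}\label{thm:finite}
Let $M$ be any non-quasianalytic weight sequence and $l\in\N$.
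\begin{enumerate}
\item If $\#E<2^{l+1}$ and $\Ga^l_a(M)\ne\emptyset$ for all $a\in E$, then $f$ has an extension $F$ with
\begin{equation}\label{eq:mainbound}
|\p^\al F|\le 2\,(2^{12}n)^{|\al|}\,(3+\log\mu_{|\al|+1})\,M_{|\al|},\qquad\al\in\N^n.
\end{equation}
\item For every $\La>0$ there are a set $E$ with $\#E=2^{l+1}$ and a function $f$ on $E$ such that $\Ga^l_a(M)\ne\emptyset$ for all $a\in E$, whereas every smooth extension $F$ satisfies $\sup|\p_1^mF|\ge\La$ for $m=2^{l+1}-1$.
\end{enumerate}
\end{theorem}

So $\lfloor\log_2\#E\rfloor$ refinements suffice, with constants independent of $E$, and this number cannot be lowered by one.

For strong weights the test can be written out as a list of inequalities. For a series $P=\sum_\al P^\al X^\al/\al!$ let $T^{<p}_aP(x):=\sum_{|\al|<p}P^\al(x-a)^\al/\al!$. Throughout, $|x|:=|x_1|+\dots+|x_n|$. Let $\De^0_a(B)$ consist of the $P\in H_a$ with $|P^\al|\le B_{|\al|}$ for all $\al$. Let $\De^{l+1}_a(B)$ consist of the $P\in\De^l_a(B)$ such that for each $b\in E$ some $R\in\De^l_b(B)$ satisfies
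\begin{equation}\label{eq:taylor}
|R^\al-\p^\al T^{<p}_aP(b)|\le B_p\,\frac{|b-a|^{p-|\al|}}{(p-|\al|)!}\qquad\text{whenever }|\al|<p.
\end{equation}
By Taylor's formula, $\Ga^l_a(B)\subseteq\De^l_a(B)$.

\begin{theorem}\label{thm:explicit}
Let $\om$ and $\si$ be weight functions satisfying \eqref{eq:heir}, let $B$ be a bound for $\cB^{\{\si\}}$, and let $f:E\to\R$ with $E\subseteq\R^n$ arbitrary. Each of the following conditions implies that $f$ has an extension in $\cB^{\{\om\}}$:
\begin{enumerate}
\item $\De^l_a(B)\ne\emptyset$ for all $a\in E$ and $l\in\N$.
\item $n=1$, and the divided differences satisfy $|f[x_0,\dots,x_j]|\le B_j/j!$ for all $j$ and all distinct $x_0,\dots,x_j\in E$.
\end{enumerate}
If $\om$ is strong and $\si=\om$, then the validity of \textup{(1)} for some bound $B$ characterizes the restrictions of $\cB^{\{\om\}}$ to $E$, and so does that of \textup{(2)} on the line.
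\end{theorem}

Part (2) is the ultradifferentiable counterpart of the theorems of Whitney \cite{Whitney34b} and Merrien \cite{Merrien66}. For example, a function on a subset of $\R$ extends to a function of Gevrey order $s>1$, with global estimates, exactly if $|f[x_0,\dots,x_j]|\le C^{j+1}j!^{s-1}$ for some $C$.

We prove Theorems \ref{thm:main}, \ref{thm:finite}(1), and \ref{thm:explicit}(1) for more general families $(H_a)$. They cover vector valued functions and constraints $F(a)\in C_a$ with closed convex sets $C_a$, hence non-negative extension and linear systems with arbitrary coefficients. They also cover prescribed jets, so that the sufficiency in Theorem \ref{thm:known} is a special case.

The results have two limitations. If $\om$ is not strong, then \eqref{eq:Gamma} reduces Question \ref{Q} to interpolation of jets at two points, but that test is not equivalent to \eqref{eq:taylor}; see Remark \ref{rem:strong}. In a quasianalytic class a jet determines the function, and our criterion has no content.

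Refinements of the type \eqref{eq:taylor}, for jets of a fixed finite order, were used by Fefferman and Klartag \cite{FK09} and by Fefferman, Israel, and Luli \cite{FIL16}; compare also \cite{FS18}. Their extension arguments are inductions inside a finite dimensional space of jets, with constants that depend on its dimension. We proceed differently. Instead of Whitney cubes we take a full grid at each scale, and we attach a local solution to each \emph{chain} of cubes of decreasing size. The local solutions are glued by products of partitions of unity, one factor for each scale. Then a local solution has to be compared only with that of its parent chain, never with that of a neighbor. The main point is to choose the factors so that the estimate for their product does not deteriorate with their number.

Several ingredients are borrowed. The estimate for flat functions is proved by the method of Bang \cite{Bang53} and Cohen \cite{Cohen68}. Taylor polynomials whose degree depends on the scale appear in \cite{Dynkin80,CC94,RS19}. The logarithmic count rests on the heavy path idea of Sleator and Tarjan \cite{ST83}, and Proposition \ref{prop:plane} adapts the mechanism of Paw{\l}ucki's examples \cite{Pawlucki98}.

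Section \ref{sec:spaces} fixes the setting. Section \ref{sec:scales} contains the estimates that involve only the weights, and Section \ref{sec:partition} the gluing construction. The theorems are proved in Section \ref{sec:extension}.

\section{Ultradifferentiable classes and bundles of jets}\label{sec:spaces}

We let $\N=\{0,1,2,\dots\}$. Distances and diameters in $\R^n$ refer to the norm $|x|=\sum_i|x_i|$. Monotonicity is meant in the weak sense.

\subsection{Weight sequences}

A \emph{weight sequence} is a sequence $M_j=\mu_0\mu_1\cdots\mu_j$ with $1=\mu_0\le\mu_1\le\cdots$ and $\mu_j\to\infty$. The quotients of sequences named $L$ and $N$ are written $\la_j$ and $\nu_j$. We call $M$ \emph{non-quasianalytic} if $\sum_j1/\mu_j<\infty$. The associated function is
\[
\om_M(t):=\sup_{j\in\N}\log\frac{t^j}{M_j}=\sum_{j\ge1}\log^+\frac t{\mu_j},\qquad t>0.
\]
If $\mu_j\le t\le\mu_{j+1}$, the supremum is attained at $j$. Termwise integration gives
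\begin{equation}\label{eq:kappa}
\int_1^\infty\frac{\om_M(tu)}{u^2}\,du=\om_M(t)+t\sum_{j\ge1}\frac1{\max\{\mu_j,t\}},\qquad t\ge1.
\end{equation}

\subsection{Weight functions}

A \emph{weight function} is a continuous increasing $\om:[0,\infty)\to[0,\infty)$ that vanishes on $[0,1]$, is convex in $\log t$, and satisfies $\om(2t)=O(\om(t))$, $\om(t)=O(t)$, and $\log t=o(\om(t))$ as $t\to\infty$. The normalization on $[0,1]$ does not affect the classes. It is \emph{non-quasianalytic} if $\int_1^\infty\om(t)t^{-2}\,dt<\infty$, which is implied by \eqref{eq:heir}. Its weight matrix consists of the sequences
\[
W^\xi_j:=\sup_{t\ge1}t^je^{-\om(t)/\xi},\qquad\xi>0.
\]
We need the following facts from \cite[Section 2]{RS19} and \cite[Section 5]{RS14}.
\begin{enumerate}
\item[(W1)] Each $W^\xi$ is a weight sequence, and its quotients $\vt^\xi_j$ increase with $\xi$.
\item[(W2)] $W^\xi_{j+1}\le W^{2\xi}_1W^{2\xi}_j$.
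\item[(W3)] For each $\rho\ge1$ there is $\gamma\ge1$ with $\sup_j\rho^jW^\xi_j/W^{\gamma\xi}_j<\infty$ for all $\xi>0$.
\item[(W4)] $\om_{W^\xi}\le\om/\xi$, and $\om(t)=O(\om_{W^\xi}(t))$ as $t\to\infty$.
\end{enumerate}
If $\om$ is non-quasianalytic, then so is each $W^\xi$, by (W4) and \eqref{eq:kappa}.

\subsection{The classes and their bounds}

For a weight sequence $M$ we let $W^\xi$ be the weight sequence with quotients $\vt^\xi_j=\max\{1,\xi\mu_j\}$, $j\ge1$. Up to a factor that is bounded above and below, $W^\xi_j$ equals $\xi^jM_j$. Both kinds of weights can now be treated at once.

\begin{definition}
A positive sequence $B$ is a \emph{bound} for the Roumieu class ($\cB^{\{\om\}}$ or $\cB^{\{M\}}$) if $\sup_jB_j/W^\xi_j<\infty$ for some $\xi>0$. It is a bound for the Beurling class ($\cB^{(\om)}$ or $\cB^{(M)}$) if this holds for all $\xi>0$. The class itself is the union of the sets $\bB(B)$ over its bounds.
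\end{definition}

In all cases of Theorem \ref{thm:main} we have
\begin{equation}\label{eq:absorb}
\forall\rho\ge1\ \exists\gamma\ge1\ \forall\xi>0:\quad
\sup_j\frac{\rho^j\,(3+\log\vt^\xi_{j+1})\,W^\xi_j}{W^{\gamma\xi}_j}<\infty.
\end{equation}
For weight sequences this follows from \eqref{eq:growth}. For weight functions use $3+\log\vt^\xi_{j+1}\le3\vt^\xi_{j+1}$, (W2), and (W3).

\begin{lemma}\label{lem:bounds}
Let $\cB$ be as in Theorem \ref{thm:main} and let $B$ be a bound for $\cB$. There are a non-quasianalytic weight sequence $N$ and $C>0$ such that $B\le CN$ and such that $(\rho^j(3+\log\nu_{j+1})N_j)_j$ is a bound for $\cB$ for every $\rho\ge1$.
\end{lemma}

\begin{proof}
In the Roumieu case take $N=W^\xi$ with $\xi$ large and use \eqref{eq:absorb}.

In the Beurling case \eqref{eq:absorb} gives $B_j/W^\xi_j\to0$ for each $\xi$. Choose $j_1<j_2<\cdots$ such that $B_j\le W^{1/s}_j$ for $j\ge j_s$ and $\sum_{j\ge j_s}1/\vt^{1/s}_j\le2^{-s}$. Put $\xi_j:=1/s$ for $j_s\le j<j_{s+1}$, and $\xi_j:=1$ for $j<j_1$. Let $\nu_j:=\max_{i\le j}\vt^{\xi_i}_i$. Then $N$ is non-quasianalytic, and $N_j\ge W^{\xi_j}_j\ge B_j$ for $j\ge j_1$. For each $\xi$ we have $\nu_j\le\vt^\xi_j$ for all large $j$. So the last assertion follows from \eqref{eq:absorb}, where $\gamma$ does not depend on $\xi$.
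\end{proof}

\subsection{Bundles}

From now on functions may take values in $\R^d$, equipped with any norm. No constant will depend on $d$.

\begin{definition}\label{def:bundle}
A \emph{bundle} over $E\subseteq\R^n$ is a family $H=(H_a)_{a\in E}$ of subsets of $\R[[X_1,\dots,X_n]]^d$ with two properties:
\begin{enumerate}
\item $H_a$ is closed under coefficientwise convergence.
\item If $P_1,\dots,P_s\in H_a$, and $\theta_1,\dots,\theta_s\ge0$ are smooth functions with sum $1$ near $a$, then $\sum_i(j^\infty_a\theta_i)P_i\in H_a$.
\end{enumerate}
A \emph{section} of $H$ is a smooth function $F$ on $\R^n$ with $j^\infty_aF\in H_a$ for all $a\in E$.
\end{definition}

Examples are $H_a=\{P:P^0\in C_a\}$ with $C_a\subseteq\R^d$ closed and convex, and $H_a=\{P_a\}$. Question \ref{Q} is the case $d=1$, $C_a=\{f(a)\}$.

The definitions of $\Ga^l_a(B)$ and $\De^l_a(B)$ make sense for any bundle. These sets decrease with $l$. They increase if $B$ is enlarged or if $E$ is replaced by a subset containing $a$. Multiplying $H$ and $B$ by the same positive constant multiplies them by that constant.

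\begin{lemma}\label{lem:compact}
If the restriction of $H$ to each finite subset of $E$ has a section in $\bB(B)$, then $H$ has a section in $\bB(B)$.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, $\bB(B)$ is compact for locally uniform convergence of all derivatives. The sets $\{F\in\bB(B):j^\infty_aF\in H_a\}$ are closed and have the finite intersection property.
\end{proof}

\section{The scales of a weight sequence}\label{sec:scales}

In this section and the next, $M$ is a fixed non-quasianalytic weight sequence.

\subsection{Truncated sequences}

For $t\ge1$ put
\[
\mu_j(t):=\max\{\mu_j,t\},\qquad r(t):=\sum_{j\ge1}\frac1{\mu_j(t)},
\]
and
\begin{equation}\label{eq:Mt}
M_j(t):=e^{-\om_M(t)}\mu_1(t)\cdots\mu_j(t)=M_j\prod_{i>j}\min\Big\{1,\frac{\mu_i}t\Big\}.
\end{equation}
Thus $M_j(t)$ decreases in $t$, $M_j(1)=M_j$, and
\begin{gather}
t^je^{-\om_M(t)}\le M_j(t)\le M_j\min\{1,\mu_{j+1}/t\},\label{eq:Mt1}\\
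\mu_1(t)\cdots\mu_i(t)\,M_j(t)\le M_{i+j}(t).\label{eq:Mt2}
\end{gather}
The function $r$ is continuous and decreases to $0$, while $tr(t)$ increases. Put $t_0:=1$ and $r_k:=4^{-k}r(1)$, and choose $t_k$ with $r(t_k)=r_k$. Then $t_{k+1}\ge4t_k$. Hence \eqref{eq:Mt1} yields
\begin{equation}\label{eq:sum}
\sum_{k\ge0}M_j(t_k)\le M_j\sum_{k\ge0}\min\{1,4^{-k}\mu_{j+1}\}\le(3+\log\mu_{j+1})M_j.
\end{equation}

\subsection{Flat functions}

\begin{lemma}\label{lem:flat}
Let $D\in\bB(M)$ with $j^\infty_aD=0$, and let $t\ge1$. Then
\[
|\p^\al D(x)|\le2^{|\al|}M_{|\al|}(t)\qquad\text{for }|x-a|\le r(t)/4\text{ and all }\al.
\]
\end{lemma}

\begin{proof}
Let $u_j(s)$ be the maximum of $|\p^\al D(x)|/M_j(t)$ over $|\al|=j$ and $|x-a|\le s$. Then $u_j(0)=0$, and integration along rays from $a$ gives
\begin{equation}\label{eq:step}
u_j(s')\le u_j(s)+(s'-s)\,\mu_{j+1}(t)\,u_{j+1}(s'),\qquad s\le s'.
\end{equation}
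Let $p$ be the number of $i\ge1$ with $\mu_i<t$. For $j\ge p$ we have $M_j(t)=M_j$, so $u_j\le1$. Fix $K\in\N$ and put $s_k:=\frac14\sum_{k<i\le K}1/\mu_i(t)$. We claim that
\[
u_j(s_k)\le2^{j-k}\qquad\text{for }0\le k\le K,\ j\in\N.
\]
This is clear if $k=K$ or $j\ge\max\{k,p\}$. In all other cases $\mu_{j+1}(t)\le\mu_{k+1}(t)$, because $j<k$ or $\mu_{j+1}(t)=t$. By downward induction on $k$, and for fixed $k$ on $j$, \eqref{eq:step} gives
\[
u_j(s_k)\le u_j(s_{k+1})+\tfrac14u_{j+1}(s_k)\le2^{j-k-1}+\tfrac14\,2^{j+1-k}=2^{j-k}.
\]
Now take $k=0$ and let $K\to\infty$.
\end{proof}

\subsection{Comparison with a second sequence}

The next lemma is needed only for Theorem \ref{thm:explicit}. Let $L$ be a weight sequence and $c_0\ge0$ a constant with
\begin{equation}\label{eq:LM}
\om_M(t)+tr(t)\le\om_L(t)+c_0,\qquad t\ge1.
\end{equation}
Put $p_0:=0$ and $p_k:=\#\{i\ge1:\la_i\le t_k\}$ for $k\ge1$. Then $p_k$ increases to infinity.

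\begin{lemma}\label{lem:compare}
If $p_k\le i\le p_{k+1}$, $j\le i$, and $0\le\de\le r_{k+1}$, then
\[
L_i\,\frac{\de^{i-j}}{(i-j)!}\le e^{c_0}M_j(t_k).
\]
\end{lemma}

\begin{proof}
The number $u:=\max\{t_k,\la_i\}$ lies in $[t_k,t_{k+1}]$ and in $[\la_i,\la_{i+1}]$. So $\de\le r(u)$ and $L_i=u^ie^{-\om_L(u)}$. By \eqref{eq:LM} and \eqref{eq:Mt1}, the left-hand side equals
\[
u^je^{-\om_L(u)}\frac{(u\de)^{i-j}}{(i-j)!}\le u^je^{-\om_L(u)+ur(u)}\le e^{c_0}M_j(u)\le e^{c_0}M_j(t_k).\qedhere
\]
\end{proof}

\section{A nested partition of unity}\label{sec:partition}

\subsection{One partition for each scale}

Let $\cD_k$ be a grid of closed cubes of side $r_k/(128n)$ that tiles $\R^n$. For $Q\in\cD_k$ let $Q^*$ be the concentric closed cube of twice the side. Then $\diam Q^*=r_k/64$.

We use the following standard fact \cite[Theorem 1.3.5 and its proof]{Hoermander}. If $0<b_1\le b_2\le\cdots$ and $\be:=\sum_j1/b_j<\infty$, then the infinite convolution of the normalized indicator functions of the intervals $[-1/b_j,1/b_j]$ is a smooth function $\phi\ge0$. It has integral $1$ and support in $[-\be,\be]$, and $\|\phi^{(j)}\|_{L^1}\le b_1\cdots b_j$.

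\begin{lemma}\label{lem:partition}
For each $k$ there are numbers $0<b_{k,1}\le b_{k,2}\le\cdots$ and smooth functions $\theta_Q\ge0$, $Q\in\cD_k$, with support in $Q^*$ and with sum $1$, such that
\begin{align}
\sum_{Q\in\cD_k}|\p^\al\theta_Q|&\le b_{k,1}\cdots b_{k,|\al|},&&\al\in\N^n,\label{eq:part1}\\
b_{0,j}+b_{1,j}+\dots+b_{k,j}&\le2^{11}n\,\mu_j(t_k),&&j\ge1.\label{eq:part2}
\end{align}
\end{lemma}

\begin{proof}
Define
\[
b_{k,j}:=512\,n\,\mu_j(t_k)\sqrt{r(\mu_j(t_k))/r_k}.
\]
This increases in $j$, since $u^2r(u)$ increases in $u$. Put $R_j:=\sum_{i\ge j}1/\mu_i(t_k)$. Then $R_1=r_k$ and $r(\mu_j(t_k))\ge R_j$. Therefore
\[
\sum_{j\ge1}\frac1{b_{k,j}}\le\frac{\sqrt{r_k}}{512\,n}\sum_{j\ge1}\frac{R_j-R_{j+1}}{\sqrt{R_j}}\le\frac{\sqrt{r_k}}{512\,n}\cdot2\sqrt{R_1}=\frac{r_k}{256\,n},
\]
which is half the side of the cubes. Let $\phi$ be the function belonging to $(b_{k,j})_j$, and set $\Phi(x):=\phi(x_1)\cdots\phi(x_n)$ and $\theta_Q:=\Phi*\mathbf 1_Q$. These functions have the required support and sum. The left-hand side of \eqref{eq:part1} is at most $\|\p^\al\Phi\|_{L^1}$, and this is at most $b_{k,1}\cdots b_{k,|\al|}$ by monotonicity in $j$.

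To prove \eqref{eq:part2}, split the levels $i\le k$ into two groups. If $t_i\ge\mu_j$, then $b_{i,j}=512\,n\,t_i$, and these terms add up to at most $512\,n\cdot\frac43t_k$. Let $i^*$ be the largest of the remaining levels, if there are any. For $i\le i^*$ we have $r(\mu_j)/r_i\le r_{i^*}/r_i=4^{i-i^*}$, hence $b_{i,j}\le512\,n\,\mu_j2^{i-i^*}$. These terms add up to at most $512\,n\cdot2\mu_j$.
\end{proof}

\subsection{Chains of cubes}

A \emph{chain of level $k$} is any tuple $c=(Q_0,\dots,Q_k)$ with $Q_i\in\cD_i$. For $k\ge1$ its \emph{parent} is $c^-:=(Q_0,\dots,Q_{k-1})$. We put
\[
\Theta_c:=\theta_{Q_0}\cdots\theta_{Q_k},\qquad K_c:=Q_0^*\cap\dots\cap Q_k^*.
\]
The $\Theta_c$ of level $k$ form a locally finite partition of unity. The support of $\Theta_c$ lies in $K_c$, and $\diam K_c\le r_k/64$. The sum of $\Theta_c$ over all chains with a given parent $c'$ is $\Theta_{c'}$.

\begin{lemma}\label{lem:chains}
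For all $k$ and $\al$,
\[
\sum_{c\text{ of level }k}|\p^\al\Theta_c|\le(2^{11}n)^{|\al|}\mu_1(t_k)\cdots\mu_{|\al|}(t_k).
\]
\end{lemma}

\begin{proof}
Write $\p^\al$ as a product of $m=|\al|$ first order derivatives. By the product rule, $\p^\al\Theta_c$ is a sum over all maps $\pi:\{1,\dots,m\}\to\{0,\dots,k\}$, where $\pi(s)$ indicates the factor on which the $s$-th derivative falls. For fixed $\pi$, the sum over $c$ of the absolute values factors into $k+1$ sums as in \eqref{eq:part1}. It is therefore at most
\[
\prod_{i=0}^kb_{i,1}\cdots b_{i,\#\pi^{-1}(i)}\le\prod_{s=1}^mb_{\pi(s),s}.
\]
Here we used that the $j$-th smallest element of $\pi^{-1}(i)$ is at least $j$. Summation over $\pi$ gives $\prod_{s=1}^m(b_{0,s}+\dots+b_{k,s})$, and \eqref{eq:part2} applies.
\end{proof}

In what follows, $G_{c^-}$ means $0$ if $c$ has level $0$.

\begin{proposition}[Gluing along chains]\label{prop:glue}
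Let a smooth function $G_c$ on $\R^n$ be given for each chain $c$. Suppose that there is $A>0$ such that, for all $k$, all $c$ of level $k$, and all $\al$,
\begin{equation}\label{eq:parent}
|\p^\al(G_c-G_{c^-})|\le A\,2^{|\al|}M_{|\al|}(t_k)\qquad\text{on }K_c.
\end{equation}
Then the functions $F_k:=\sum_{c\text{ of level }k}\Theta_cG_c$ converge uniformly with all derivatives to a function $F$ with
\[
|\p^\al F|\le A\,(2^{12}n)^{|\al|}(3+\log\mu_{|\al|+1})M_{|\al|}.
\]
\end{proposition}

\begin{proof}
With $F_{-1}:=0$ we have $F_k-F_{k-1}=\sum_{c\text{ of level }k}\Theta_c(G_c-G_{c^-})$. By the Leibniz rule, Lemma \ref{lem:chains}, and \eqref{eq:Mt2},
\begin{align*}
|\p^\al(F_k-F_{k-1})|&\le A\sum_{\be\le\al}\binom\al\be(2^{11}n)^{|\be|}\,2^{|\al-\be|}M_{|\al|}(t_k)\\
&=A\,(2^{11}n+2)^{|\al|}M_{|\al|}(t_k).
\end{align*}
Sum over $k$ and use \eqref{eq:sum}.
\end{proof}

\section{The extension theorems}\label{sec:extension}

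For a set $E$ and a chain $c$ we put $E_c:=E\cap K_c$, and we call $c$ \emph{active} if $E_c\ne\emptyset$. The parent of an active chain is active.

\subsection{Preliminaries}

Each active chain will get a base point in $E$. A change of base point uses up one refinement, so changes should be rare.

\begin{lemma}\label{lem:base}
Let $\#E<2^{l+1}$. To each active chain $c$ one can assign $a_c\in E$ and $l_c\in\{0,\dots,l\}$ such that:
\begin{enumerate}
\item If $c$ has level $k$, then $|x-a_c|\le r_k/32$ for all $x\in K_c$.
\item If $c$ has positive level, then either $(a_c,l_c)=(a_{c^-},l_{c^-})$ or $l_c<l_{c^-}$.
\item There is $k_0$ such that $E_c=\{a_c\}$ and $l_c=0$ whenever $c$ has level at least $k_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y\subseteq E$ be non-empty. Call $Y'\subseteq Y$ a \emph{majority} of $Y$ if $\#Y'>\#Y/2$. Fix a point $a(Y)$ in a majority of least diameter. Any two majorities meet, so
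\begin{equation}\label{eq:center}
\dist(a(Y),Y')\le\diam Y'\qquad\text{for every majority }Y'\text{ of }Y.
\end{equation}

For active $c$ define $Y_c$ recursively. If $c$ has positive level and $E_c$ is a majority of $Y_{c^-}$, let $Y_c:=Y_{c^-}$. Otherwise let $Y_c:=E_c$. Then $E_c$ is always a majority of $Y_c$. Put $a_c:=a(Y_c)$ and $l_c:=\lfloor\log_2\#Y_c\rfloor$.

By \eqref{eq:center}, $|x-a_c|\le2\diam K_c$ for $x\in K_c$, which is (1). If $Y_c\ne Y_{c^-}$, then $E_c\subseteq Y_{c^-}$ is not a majority, so $\#Y_c\le\#Y_{c^-}/2$. This gives (2). For large level, $E_c$ is a single point, and being a majority of $Y_c$ it equals $Y_c$. This gives (3).
\end{proof}

\subsection{The two-point criterion}

The following theorem contains Theorem \ref{thm:finite}(1).

\begin{theorem}\label{thm:bundle}
Let $M$ be a non-quasianalytic weight sequence and $H$ a bundle over a set $E$ with $\#E<2^{l+1}$. If $\Ga^l_a(M)\ne\emptyset$ for all $a\in E$, then $H$ has a section satisfying \eqref{eq:mainbound}.
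\end{theorem}

\begin{proof}
Write $\Ga^i_a:=\Ga^i_a(M)$ and take $a_c,l_c$ from Lemma \ref{lem:base}. We choose $G_c\in\bB(M)$ recursively so that
\[
j^\infty_{a_c}G_c\in\Ga^{l_c}_{a_c}\qquad\text{for all active }c.
\]
For inactive $c$ let $G_c:=G_{c^-}$. For active $c$ of level $0$ a choice is possible since $l_c\le l$. Let $c$ be active of positive level. If $(a_c,l_c)=(a_{c^-},l_{c^-})$, let $G_c:=G_{c^-}$. Otherwise $l_c<l_{c^-}$, and \eqref{eq:Gamma} provides $G_c\in\bB(M)$ with
\[
j^\infty_{a_{c^-}}G_c=j^\infty_{a_{c^-}}G_{c^-},\qquad j^\infty_{a_c}G_c\in\Ga^{l_{c^-}-1}_{a_c}\subseteq\Ga^{l_c}_{a_c}.
\]

We check \eqref{eq:parent} with $A=2$. At level $0$ it holds because $M_j(t_0)=M_j$. Let $c$ be active of level $k\ge1$. The function $(G_c-G_{c^-})/2$ belongs to $\bB(M)$ and is flat at $a_{c^-}$. For $x\in K_c\subseteq K_{c^-}$ we have $|x-a_{c^-}|\le r_{k-1}/32\le r(t_k)/4$. So Lemma \ref{lem:flat} applies.

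Proposition \ref{prop:glue} now gives $F$ with \eqref{eq:mainbound}. By Lemma \ref{lem:base}(3), $G_c=G_{c^-}$ for all chains of level above $k_0$, so $F=F_{k_0}$. Let $b\in E$. Near $b$, only the finitely many chains $c$ of level $k_0$ with $b\in K_c$ contribute to $F$. They all have $a_c=b$, hence $j^\infty_bG_c\in H_b$. By Definition \ref{def:bundle}(2),
\[
j^\infty_bF=\sum_c(j^\infty_b\Theta_c)(j^\infty_bG_c)\in H_b.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We argue for an arbitrary bundle $H$. If $F\in\bB(B)$ is a section, then $j^\infty_aF\in\Ga^l_a(B)$ for all $a$ and $l$, by induction on $l$ with $G=F$.

Conversely, assume (2), and take $N$ and $C$ from Lemma \ref{lem:bounds}. After dividing $H$ by $C$, all $\Ga^l_a(N)$ are non-empty. This remains true over each finite subset of $E$. By Theorem \ref{thm:bundle} and Lemma \ref{lem:compact}, $H$ has a section in $\bB(B')$, where $B'_j=2(2^{12}n)^j(3+\log\nu_{j+1})N_j$. By Lemma \ref{lem:bounds}, $B'$ is a bound for $\cB$.
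\end{proof}

On an infinite set, finitely many refinements already give a good approximate extension.

\begin{proposition}\label{prop:approx}
Let $M$ be a non-quasianalytic weight sequence, $E\subseteq\R^n$ arbitrary, and $f:E\to\R$. If $\Ga^{l+1}_a(M)\ne\emptyset$ for all $a\in E$, then some $F$ with \eqref{eq:mainbound} satisfies $|F-f|\le2e^{-\om_M(t_l)}$ on $E$.
\end{proposition}

\begin{proof}
For active $c$ of level $k\le l$ take any $a_c\in E_c$. Choose $G_c\in\bB(M)$ with $j^\infty_{a_c}G_c\in\Ga^{l+1-k}_{a_c}(M)$ and, if $k\ge1$, with the same Taylor series at $a_{c^-}$ as $G_{c^-}$. For all other chains let $G_c:=G_{c^-}$. As before, \eqref{eq:parent} holds with $A=2$, and $F=F_l$.

Let $c$ have level $l$ and $b\in E_c$. Since $j^\infty_{a_c}G_c\in\Ga^1_{a_c}(M)$, there is $G\in\bB(M)$ with $G(b)=f(b)$ such that $G-G_c$ is flat at $a_c$. Lemma \ref{lem:flat} gives $|G_c(b)-f(b)|\le2M_0(t_l)=2e^{-\om_M(t_l)}$. Finally, $F(b)$ is a convex combination of these values $G_c(b)$.
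\end{proof}

For $M_j=j!^s$ with $s>1$ one has $r(t)\asymp t^{1/s-1}$ and $\om_M(t)\asymp t^{1/s}$ for large $t$. The error is then at most $2\exp(-c\,4^{l/(s-1)})$ for $l\ge1$, with $c=c(s)>0$.

\subsection{The explicit criteria}

We turn to Theorem \ref{thm:explicit}. Its last assertion follows from the others, because the conditions are necessary by Taylor's formula and by the mean value theorem for divided differences.

Let $(W^\xi)$ and $(S^\xi)$ be the weight matrices of $\om$ and $\si$. After multiplying the data by a constant we may assume that $B=S^\xi$ for some $\xi$. Put $L_j:=2^jS^\xi_j$. Then $\om_L(t)=\om_{S^\xi}(t/2)$. By (W4) and $\si(2t)=O(\si(t))$ we get $\si\le C_1\om_L+C_1$ for some $C_1$. For $M:=W^\zeta$, the relations \eqref{eq:kappa}, (W4), and \eqref{eq:heir} give
\[
\om_M(t)+tr(t)=\int_1^\infty\frac{\om_M(tu)}{u^2}\,du\le\frac{C\si(t)+C}\zeta,\qquad t\ge1.
\]
We fix $\zeta$ so large that \eqref{eq:LM} holds for some $c_0$.

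In both parts we shall, for finite $E$, construct polynomials $G_c$ that satisfy \eqref{eq:parent} with $A=3e^{c_0}$. Proposition \ref{prop:glue} then yields a function with a bound that does not depend on $E$. By \eqref{eq:absorb} this is a bound for $\cB^{\{\om\}}$, and Lemma \ref{lem:compact} removes the restriction to finite sets.

\begin{proof}[Proof of Theorem \ref{thm:explicit}\textup{(1)}]
Let $H$ be any bundle over a finite set $E$. Take $l$ with $\#E<2^{l+1}$, and $a_c,l_c$ from Lemma \ref{lem:base}. As in the proof of Theorem \ref{thm:bundle}, choose $P_c\in\De^{l_c}_{a_c}(B)$ recursively for active $c$. At positive level, either $(a_c,P_c)=(a_{c^-},P_{c^-})$, or \eqref{eq:taylor} holds with
\[
(a,P,b,R)=(a_{c^-},P_{c^-},a_c,P_c).
\]
For active $c$ of level $k$ put $G_c:=T^{<p_{k+1}}_{a_c}P_c$. For inactive $c$ put $G_c:=G_{c^-}$.

Let $c$ be active of level $k$, let $x\in K_c$ and $j=|\al|$, and use the notation $a,P,b,R$ above. Then $G_c-G_{c^-}=U+V$ with
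\[
U:=T^{<p_{k+1}}_bR-T^{<p_k}_bR,\qquad V:=T^{<p_k}_bR-T^{<p_k}_aP,
\]
where $V:=0$ if $k=0$. We have $|R^\be|\le2^{-|\be|}L_{|\be|}$ and $|x-b|\le r_k/32\le r_{k+1}$. So Lemma \ref{lem:compare} gives
\[
|\p^\al U(x)|\le\sum_{\substack{p_k\le i<p_{k+1}\\ i\ge j}}2^{-i}L_i\frac{|x-b|^{i-j}}{(i-j)!}\le2e^{c_0}M_j(t_k).
\]
Let $k\ge1$ and $p:=p_k$. If $j\ge p$, then $\p^\al V=0$. If $j<p$, expand $\p^\al V$ at $b$. By \eqref{eq:taylor} and the binomial theorem,
\[
|\p^\al V(x)|\le L_p\frac{(|a-b|+|x-b|)^{p-j}}{(p-j)!}.
\]
Here $|a-b|+|x-b|\le|x-a|+2|x-b|\le r_k/8+r_k/16\le r_{k+1}$. By Lemma \ref{lem:compare}, $|\p^\al V(x)|\le e^{c_0}M_j(t_k)$. This proves \eqref{eq:parent}.

It remains to see that $F=\lim F_k$ is a section. Let $b\in E$ and $k\ge k_0$. All chains $c$ of level $k$ with $b\in K_c$ have $a_c=b$. So $j^\infty_bF_k$ agrees in degrees below $p_{k+1}$ with $\sum_c(j^\infty_b\Theta_c)P_c$, summed over these chains, and this series lies in $H_b$. Since $p_k\to\infty$ and $H_b$ is closed, $j^\infty_bF\in H_b$.
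\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}\textup{(2)}]
Let $E\subseteq\R$ be finite. The hypothesis reads $|f[x_0,\dots,x_i]|\le2^{-i}L_i/i!$. For $Z\subseteq E$ let $I_Z$ be the polynomial of degree less than $\#Z$ that agrees with $f$ on $Z$, with $I_\emptyset=0$. We shall choose $Z_c\subseteq E$ and put $G_c:=I_{Z_c}$.

Call a chain $c$ of level $k$ \emph{crowded} if $\#E_c>p_{k+1}$ and, in case $k\ge1$, its parent is crowded. Choose the nodes as follows.
\begin{itemize}
\item If $c$ is crowded, let $Z_c\subseteq E_c$ have $p_{k+1}$ elements.
\item If $c$ is not crowded and $k=0$, let $Z_c:=E_c$.
\item If $c$ is not crowded but $c^-$ is, let $E_c\subseteq Z_c\subseteq E_{c^-}$ with $\#Z_c=\max\{\#E_c,p_k\}$. This is possible since $\#E_{c^-}>p_k$.
\item If $c^-$ is not crowded, let $Z_c:=Z_{c^-}$.
\end{itemize}
Then $E_c\subseteq Z_c$ whenever $c$ is not crowded.

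We check \eqref{eq:parent}. In the last case there is nothing to prove. In the other cases $p_k\le\#Z_c\le p_{k+1}$. Moreover, $K_c$, $Z_c$, and (if $k\ge1$) $Z_{c^-}$ lie in a common interval of length $\de:=r_k/16\le r_{k+1}$. Let $p:=p_k$, enumerate $Z_c$ as $z_0,z_1,\dots$, and let $Z':=\{z_0,\dots,z_{p-1}\}$. By Newton's formula,
\[
I_{Z_c}-I_{Z'}=\sum_{p\le i<\#Z_c}f[z_0,\dots,z_i]\,(x-z_0)\cdots(x-z_{i-1}).
\]
On $K_c$, the $j$-th derivative of the $i$-th term vanishes if $j>i$ and is otherwise at most $2^{-i}L_i\de^{i-j}/(i-j)!$ in absolute value. By Lemma \ref{lem:compare} the sum contributes at most $2e^{c_0}M_j(t_k)$.

If $p=0$, then $I_{Z'}=G_{c^-}=0$. Otherwise $Z'$ and $Z_{c^-}$ both have $p$ elements, and one passes from one to the other by at most $p$ exchanges of a single node. If $Z$ denotes the $p-1$ nodes that stay, an exchange of $z$ for $z'$ changes the interpolant by
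\[
(z'-z)\,f[Z,z,z']\prod_{y\in Z}(x-y).
\]
On $K_c$, the $j$-th derivative of this polynomial vanishes if $j\ge p$ and is otherwise at most $2^{-p}L_p\de^{p-j}/(p-j)!$ in absolute value. As $p2^{-p}\le1$, all exchanges together contribute at most $e^{c_0}M_j(t_k)$. This proves \eqref{eq:parent}.

If $p_{k+1}\ge\#E$, no chain of level $k$ is crowded. Then $G_c=f$ on $E_c$ for all these chains, so $F_k=f$ on $E$. Hence $F=f$ on $E$.
\end{proof}

\begin{remark}\label{rem:strong}
The characterizations in Theorem \ref{thm:explicit} hold only for strong weights. If $\om$ is non-quasianalytic and not strong, then by Abanin's theorem \cite{Abanin01} (see also \cite[Theorem 1.1]{RS19}) some Whitney ultrajet of class $\cB^{\{\om\}}$ on $[0,1]$ has no extension in $\cB^{\{\om\}}$. Its component of order zero passes both tests with a bound for $\cB^{\{\om\}}$, and it determines the jet.
\end{remark}

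\subsection{Optimality}

We use the standard fact that $\cB^{(M)}$ contains cut-off functions with arbitrarily small support if $M$ is non-quasianalytic; see \cite{Rainer22}.

\begin{proof}[Proof of Theorem \ref{thm:finite}\textup{(2)}]
Put $h:=l+1$ and $m:=2^h-1$. We identify $\R$ with the first coordinate axis. For numbers $0<\de_1\le1$ and $0<\de_{i+1}\le\de_i/4$, to be chosen below, let
\[
E:=\Big\{\sum_{i=1}^h\varepsilon_i\de_i:\varepsilon_i\in\{0,1\}\Big\},\qquad f(x):=\La x_1^m.
\]
We call $\varepsilon_1,\dots,\varepsilon_h$ the digits of a point. Two points that differ in one of the first $i$ digits have distance at least $\frac23\de_i$. The divided difference of $f$ on all of $E$ is $\La$, so for every smooth extension $F$ the derivative $\p_1^mF$ takes the value $m!\,\La$.

For $z\in E$ the polynomial
\[
T_z(x):=\La\Big(x_1^m-\prod_{y\in E\setminus\{z\}}(x_1-y)\Big)
\]
agrees with $f$ on $E\setminus\{z\}$. Its coefficients are $O(\La\de_1)$, and those of $T_{z'}-T_z$ are $O(\La|z-z'|)$, with constants depending only on $m$.

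For $\de>0$ fix $\chi_\de\in\cB^{(M)}$ that equals $1$ on $\{|x|\le\de/4\}$ and has support in $\{|x|<\de/2\}$. By the Leibniz rule, for fixed $\de$ and $|b|\le2$, the product of $\chi_\de(\cdot-b)$ with a polynomial of degree at most $m$ lies in $\frac12\bB(M)$ once the coefficients are small enough, uniformly in $b$. So we can choose $\de_1,\de_2,\dots,\de_h$ successively such that
\[
\chi_8T_z\in\tfrac12\bB(M),\qquad\chi_{\de_i}(\cdot-b)\,(T_{z'}-T_z)\in\tfrac12\bB(M)
\]
for all $b,z,z'\in E$ and $1\le i<h$ with $|z-z'|=\de_{i+1}$. Note that $\chi_8=1$ near $E$.

We claim that $j^\infty_aT_z\in\Ga^{h-i}_a(M)$ whenever $a,z\in E$ differ in one of the first $i$ digits. For $i=h$ this holds because $T_z(a)=f(a)$. Let $i<h$ and assume the claim for $i+1$. Then $j^\infty_aT_z\in\Ga^{h-i-1}_a(M)$. Let $b\in E$. If $b$ and $z$ differ in one of the first $i+1$ digits, then $G=\chi_8T_z$ meets the requirement in \eqref{eq:Gamma}. Otherwise let $z'$ arise from $z$ by changing digit $i+1$, and put
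\[
G:=\chi_8T_z+\chi_{\de_i}(\cdot-b)\,(T_{z'}-T_z)\in\bB(M).
\]
Now $a$ and $b$ differ in one of the first $i$ digits, so $G=T_z$ near $a$. Near $b$ we have $G=T_{z'}$. Since $b$ and $z'$ differ in digit $i+1$, $j^\infty_bG\in\Ga^{h-i-1}_b(M)$. This proves the claim. The case $i=1$ shows that $\Ga^l_a(M)\ne\emptyset$ for all $a\in E$.
\end{proof}

Let $\|F\|_{C^m}:=\max_{|\al|\le m}\sup|\p^\al F|$. On the line, Theorem \ref{thm:explicit}(2) has the following consequence. If \eqref{eq:heir} holds, and $f$ has for each $m$ an extension with $\|F\|_{C^m}\le B_m$, where $B$ is a bound for $\cB^{\{\si\}}$, then $f$ has an extension in $\cB^{\{\om\}}$. In the plane this fails, however much loss of regularity one accepts.

\begin{proposition}\label{prop:plane}
Let $L$ and $M$ be weight sequences, with $L$ non-quasianalytic. There are a compact set $E\subseteq\R^2$ and $f:E\to\R$ such that $f$ has for each $m$ a $C^m$ extension with $\|F\|_{C^m}\le L_m$, but no extension in $\cB^{\{M\}}$.
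\end{proposition}

\begin{proof}
We use coordinates $(x,y)$. For $j\ge1$ let $z_j:=(2^{-j},0)$, and let $U_j$ be the open ball with center $z_j$ and radius $2^{-j-2}$. These balls are disjoint. Take $\chi_j\in\cB^{(L)}$ with support in $U_j$ and equal to $1$ near $z_j$, and put $g_j:=jy\chi_j\in\cB^{(L)}$. Choose $1\le m_1<m_2<\cdots$ such that $\|g_j\|_{C^m}\le L_m$ for all $m\ge m_j$. Put $\La_j:=j^{m_j}M_{m_j}$.

Let $h_j$ be the product of $j\La_j(x-2^{-j})^{m_j}$ with a fixed smooth cut-off function that equals $1$ near $0$, rescaled by a factor $\de$ and centered at $z_j$. Then $\|h_j\|_{C^{m_j-1}}=O(\de)$ as $\de\to0$. We choose $\de$ so that this norm is at most $2^{-j}$ and the support lies in $U_j$.

Let $E_j:=\{z_j+(s,\La_js^{m_j}):0\le s\le\varepsilon_j\}$, with $\varepsilon_j>0$ so small that both cut-off functions equal $1$ on $E_j$. Then $g_j=h_j$ on $E_j$. Put $E:=\{0\}\cup\bigcup_jE_j$, and let $f:=g_j$ on $E_j$ and $f(0):=0$. For given $m$, the function
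\[
\sum_{m_j\le m}g_j+\sum_{m_j>m}h_j
\]
is a $C^m$ extension of $f$. Its summands have disjoint supports, so its norm is at most $L_m$.

Suppose that $F\in\cB^{\{M\}}$ extends $f$. Differentiating $F(z_j+(s,\La_js^{m_j}))=j\La_js^{m_j}$ exactly $m_j$ times at $s=0$ gives
\[
\p_x^{m_j}F(z_j)+m_j!\,\La_j\,\p_yF(z_j)=m_j!\,j\La_j.
\]
For suitable $C,\rho$ the first term is at most $C\rho^{m_j}M_{m_j}$ in absolute value. So $|\p_yF(z_j)-j|\le C(\rho/j)^{m_j}\to0$, which contradicts the boundedness of $\p_yF$.
\end{proof}

\end{document}
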